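\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
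\newcommand{\mG}{\mathcal{G}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mT}{\mathcal{T}}
\renewcommand{\bar}{\overline}
\renewcommand{\pmod}[1]{\ (\mathrm{mod}\ #1)}

\title{Bilinear forms with Kloosterman sums in the Burgess range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove power-saving bounds for bilinear (Type II) forms with Kloosterman sums modulo $c$ at lengths below $c^{3/8}$, the limit of the published results for prime moduli. If $c$ is a product of two distinct primes of the same size, we reach the Burgess length $c^{1/4+\eps}$, and more generally the range $MN>c^{1/2+\eps}$. We pass the exponent $3/8$ for all square-free moduli other than near-primes. The method applies to hyper-Kloosterman sums, and needs only periodicity from one of two factors of the modulus. As an application, Kloosterman sums modulo such products of two primes cancel along the primes in the full P\'olya--Vinogradov range.
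\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Brief background}
Many questions about primes and $L$-functions lead to the bilinear forms
\begin{equation}\label{eq:form}
\mathop{\sum_{m\le M}\sum_{n\le N}}_{(m,n,c)=1}\alpha_m\beta_nS(am,n;c),
\qquad
S(m,n;c):=\sum_{x\in(\Z/c\Z)^\times}\exp\Big(2\pi i\,\frac{mx+n\bar x}{c}\Big),
\end{equation}
with $(a,c)=1$ and arbitrary complex coefficients. By the Weil bound, \eqref{eq:form} is
\begin{equation}\label{eq:weil}
\ll\|\alpha\|\|\beta\|\,c^{o(1)}\sqrt{MNc},
\end{equation}
where $\|\cdot\|$ is the $\ell^2$ norm. One can ask how much is saved over \eqref{eq:weil} when $M=N=\sqrt c$, and how short the sums can be while some power of $c$ is still saved. This paper is about the second question.

For a prime modulus $p$, Kowalski--Michel--Sawin \cite{KMS17} went below the length $\sqrt p$, and in \cite{KMS20} they obtained a saving for $MN>p^{3/4+\eps}$, that is, for $M=N>p^{3/8+\eps}$. Fouvry--Kowalski--Michel--Sawin \cite{FKMS} extended this range to a very large class of trace functions.

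General moduli were first treated by Pascadi \cite{Pas} and Mili\'cevi\'c--Qin--Wu \cite{MQW}; the best uniform range is $M=N>c^{13/28+\eps}$, due to Blomer--Pascadi \cite{BP}. The non-abelian amplification method of \cite{Pas} reaches $c^{5/12+\eps}$ for products of two primes of the same size, and $c^{2/5+\eps}$ in its most favourable case. It is observed in \cite[\S2.5]{Pas} that a conjectural count of words in $\mathrm{PSL}_2(\Z/p\Z)$ would lead to the exponent $3/8$ once more, which suggests that this exponent is a serious barrier.

Shorter sums have been accessible when $c$ factors conveniently. Given $d\mid c$, one step of the $q$-van der Corput method \cite{BM,MQW} succeeds for $M=N>c^{\eps}\max(d,\sqrt{c/d})$, which is at best $c^{1/3+\eps}$, and iteration goes further for smooth moduli \cite{WX}. For a product of two primes of the same size, this method gives nothing below $\sqrt c$.

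\subsection{Main results}
We show that for these last moduli one can go all the way down to $c^{1/4+\eps}$, the length in Burgess's bound for character sums \cite{Bur}.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there exists $\delta>0$ with the following property. Let $c\in\Z_+$ be square-free and $M,N\in[c^\eps,c]$, and assume one of the following:
\begin{itemize}
\item[$(i)$.] $c$ has a divisor in $[c^{1/2},c^{1/2+\eps/2}]$, and $MN\ge c^{1/2+\eps}$;
\item[$(ii)$.] for some $\eta\in(0,\frac13]$, no prime factor of $c$ exceeds $c^{1-\eta}$, and $MN\ge c^{3/4-\eta/4+\eps}$.
\end{itemize}
Then for all complex sequences $(\alpha_m)$, $(\beta_n)$ and all $a\in(\Z/c\Z)^\times$,
\begin{equation}\label{eq:main}
\mathop{\sum_{m\le M}\sum_{n\le N}}_{(m,n,c)=1}\alpha_m\beta_nS(am,n;c)\ll_\eps\|\alpha\|\|\beta\|\,c^{-\delta}\sqrt{MNc}.
\end{equation}
\end{theorem}

For fixed $\eps$, part $(i)$ applies to a positive proportion of all moduli. Part $(ii)$ omits a proportion $O(\eta)$ of the square-free ones. Both come from a single estimate attached to a factorization $c=de$, in which the factor modulo $d$ is arbitrary. To state it, we put
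\[
\Kl_k(n;c):=c^{-\frac{k-1}{2}}\sum_{x_1\cdots x_k\equiv n\pmod c}\exp\Big(2\pi i\,\frac{x_1+\cdots+x_k}{c}\Big)
\]
if $(n,c)=1$, and $\Kl_k(n;c):=0$ otherwise. We also put
\[
\Theta(d,e):=\max\big(d,\ \min(e,\ d^{1/2}e^{3/4})\big).
\]

\begin{theorem}\label{thm:fact}
Let $k\ge2$ and $\eps\in(0,\frac13]$. Let $d,e\in\Z_+$ be coprime with $e$ square-free, and let $M,N\ge1$ and $X:=MN$ satisfy
\begin{equation}\label{eq:range}
\min(M,N,e)\ge X^\eps,\qquad\qquad\Theta(d,e)\le X^{1-\eps}.
\end{equation}
Then for every function $F:\Z/d\Z\to\C$ with $|F|\le1$, all complex sequences $(\alpha_m)$, $(\beta_n)$ and all $a\in(\Z/e\Z)^\times$,
\[
\mathop{\sum_{m\le M}\sum_{n\le N}}_{(mn,d)=1}\alpha_m\beta_nF(mn)\Kl_k(amn;e)\ll_{k,\eps}\|\alpha\|\|\beta\|\,X^{\frac12-\frac{\eps^2}{40000}}.
\]
\end{theorem}

By twisted multiplicativity, this also gives the ranges of Theorem \ref{thm:main} for the kernels $\Kl_k(amn;c)$.

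\begin{example}
Let $c=p_1p_2$ for primes $p_1<p_2=c^\gamma$. Taking $d=p_1$ and $e=p_2$, we save a power for
\[
M=N>c^{\min(\frac\gamma2,\ \frac14+\frac\gamma8)+\eps}.
\]
The exponent is $\frac14$ when $p_1\asymp p_2$ and $\frac3{10}$ when $\gamma=\frac35$; in these cases \cite{Pas} gives $\frac5{12}$ and $\frac25$. It stays below $\frac38$ for every $\gamma<1$.
\end{example}

\begin{remark}
The length $c^{1/4}$ is a natural stopping point. By Poisson summation, a fixed power saving for all $M=N$ near $c^{1/4}$ would solve $xy\equiv a\pmod{p_1p_2}$ with $1\le x,y\le c^{3/4-\delta}$. As far as we know, this is open when $p_1\asymp p_2$.
\end{remark}

\begin{remark}
We do not improve the exponent $3/8$ for prime moduli, and we do not treat moduli such as $p^2$ whose square-full part is very large. Our variables run over initial intervals. Finally, the savings are small: at $M=N=\sqrt c$, the bounds of \cite{Pas,BP} are much stronger.
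\end{remark}

\subsection{Applications}
Since Theorem \ref{thm:fact} allows one variable to be very short, it covers all the Type II sums in Vaughan's identity. The freedom to choose $F$ then gives cancellation over the primes in almost all progressions modulo $d$, even if these have only $X^\eps$ terms.

\begin{theorem}\label{thm:primes}
Let $k\ge2$, $\eps\in(0,\frac13]$ and $X\ge1$. Let $d,e\in\Z_+$ be coprime with $e$ square-free, $e\ge X^\eps$ and $\Theta(d,e)\le X^{1-\eps}$. Then for some $\delta=\delta(\eps)>0$ and all $a\in(\Z/e\Z)^\times$,
\[
\sum_{b\in(\Z/d\Z)^\times}\Bigg|\sum_{\substack{n\le X\\ n\equiv b\pmod d}}\Lambda(n)\Kl_k(an;e)\Bigg|\ll_{k,\eps}X^{1-\delta}.
\]
\end{theorem}

\begin{corollary}\label{cor:primes}
Let $k\ge 2$ and $\eps>0$. Let $c=p_1p_2$ for distinct primes $p_1\asymp p_2$, let $(a,c)=1$, and let $c^{1/2+\eps}\le X\le c$. Then for some $\delta=\delta(\eps)>0$,
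\[
\sum_{\text{prime }\ell\le X}\Kl_k(a\ell;c)\ll_{k,\eps}X^{1-\delta}.
\]
Moreover, as $c\to\infty$, the values $S(a,\ell;c)/\sqrt c$ at the primes $\ell\le X$ converge in distribution to the product of two independent Sato--Tate variables.
\end{corollary}

For comparison, Fouvry--Kowalski--Michel \cite{FKM14} obtain cancellation over the primes for $X>p^{3/4+\eps}$ when the modulus is a prime $p$. The range of Corollary \ref{cor:primes} is the one that completion gives for the sum over \emph{all} integers up to $X$.

\section{Outline}

\subsection{Structure of the paper}
After the preliminaries of Section \ref{sec:prelim}, the proof of Theorem \ref{thm:fact} proceeds as follows.
\begin{itemize}
\item[I] (\emph{Lattices}). Section \ref{sec:lattices} removes $F$ and the coefficients. What remains is a family of short sums, indexed by integer matrices $Z$ of rank one.
\item[II] (\emph{Complete sums}). Section \ref{sec:complete} bounds a high moment of these short sums, as $Z$ runs over a variety modulo $e$.
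\item[III] (\emph{Counting}). Section \ref{sec:counting} shows that the matrices from step I rarely coincide modulo $e$.
\end{itemize}
We assemble these steps in Section \ref{sec:bilinear} and treat sums over primes in Section \ref{sec:primes}. The rest of this section is an informal sketch for $d\approx e\approx X^{1-\eps}$ and bounded coefficients. We write $K(n)=\Kl_k(an;e)$ and call the bilinear form $\mS$.

\subsection{First steps: Cauchy--Schwarz}
Choose a multiple $q$ of $d$ such that $X/q=L^2$ is a very small power of $X$. Cauchy--Schwarz in the class of $mn$ modulo $q$ gives
\begin{equation}\label{eq:sketch}
|\mS|^2\le q\sum_{mn\equiv m'n'\pmod q}\alpha_m\beta_n\bar{\alpha_{m'}\beta_{n'}}\,K(mn)\bar{K(m'n')}.
\end{equation}
This is the opening move of the $q$-van der Corput method \cite{HB,BM}, applied to the product $mn$ in place of one variable. It amounts to embedding $\mS$ in the family of all characters modulo $q$, in the spirit of the amplification modulo a divisor in \cite{Pas}. The price is that all four variables now carry unknown coefficients.

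\subsection{The key step: Lattices}
We regroup the variables as $v=(m,n')$ and $w=(m',n)$. The congruence says that $v$ and $w$ lie in the same lattice $\{v_2\equiv uv_1\pmod q\}$. This observation is a standard way to bound multiplicative energies; see for instance \cite{Kon}. Its use here is that the coefficients split as $A(v)\bar{A(w)}$. So \eqref{eq:sketch} is a sum of about $q$ bilinear forms, each of size about $L^2\times L^2$.

In a reduced basis of the lattice, the kernel of such a form is
\[
(\bi,\bj)\longmapsto K(\bi^TZ\bj)\bar{K(\bj^TZ\bi)},\qquad|\bi|,|\bj|\ll L,
\]
where $Z$ is an integer $2\times2$ matrix with $\det Z=0$ and $Z_{12}-Z_{21}=q$. Thus the small kernels are parametrized by a \emph{surface}.

\subsection{Final steps: Complete sums and counting}
We finish in the manner of Burgess, as developed in \cite{FI,FM,KMS17}. Square-root cancellation in complete sums shows that the kernel has small norm for all but about $e$ of the $e^2$ points on the surface modulo $e$. Here we use Xu's idea \cite{Xu} of deducing stratifications from moments, following \cite{FKMS}. Our lattices give about $q$ essentially distinct points, so most of them are good once $q$ exceeds $e$ by a small power.

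\subsection{Comments on prime moduli}
One may also average over the multiples $q$ of $d$. This gives about $X^2/d$ points on a threefold with about $e^{3/2}$ bad points, and explains the term $d^{1/2}e^{3/4}$ in $\Theta(d,e)$. For $d=1$ it recovers the range $X>p^{3/4+\eps}$ of \cite{KMS20}, and no more. To reach the Burgess range at a prime in this way, one would need about $X$ small kernels parametrized by a curve. We do not know of such a family.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Implied constants may depend on $\eps$, on $k$, and on the parameters $C$ and $\kappa$ introduced below. We may always assume that $X$ is large. Vectors are columns, $x\cdot y=x^Ty$, and $\det(x,y)=x_1y_2-x_2y_1$. The letter $\F$ denotes a finite extension of $\F_p$. We fix isomorphisms $\bar{\mathbb Q}_\ell\cong\C$, and use the same symbol for the trace functions of a sheaf over all fields $\F$.

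\subsection{Sums of products of trace functions}
Only the following properties of Kloosterman sums will be used.

\begin{definition}\label{def:adm}
Let $C\in\Z_+$. A function $K:\F_p\to\C$ is \emph{$C$-admissible} if $K(0)=0$ and $K$ is the trace function on $\F_p^\times$ of a lisse sheaf $\mF$ on $\mathbb G_{m}/\F_p$ such that:
\begin{itemize}
\item[$(i)$.] $\mF$ is pure of weight $0$, and its rank and Swan conductors are at most $C$;
\item[$(ii)$.] its geometric monodromy group is connected, has a simple Lie algebra, and acts irreducibly;
\item[$(iii)$.] the inertia group at $0$ does not act by scalars.
\end{itemize}
For square-free $e$, a function modulo $e$ is $C$-admissible if it is a product of $C$-admissible functions modulo the primes $p\mid e$. Such a function is $\ll e^{o(1)}$.
\end{definition}

By work of Deligne and Katz \cite[Theorems 4.1.1 and 11.1, and \S7.4]{GKM}, the function $n\mapsto\Kl_k(an;p)$ is $k$-admissible for $p\nmid a$. Indeed, its Swan conductors are $0$ and $1$, its monodromy group is $\mathrm{SL}_k$, $\mathrm{Sp}_k$, $\mathrm{SO}_k$ (with $k$ odd) or $G_2$, and its monodromy at $0$ is a single unipotent block. Hence $n\mapsto\Kl_k(an;e)$ is $k$-admissible for $(a,e)=1$. The symmetric powers $\mathrm{Sym}^j$, $j\ge1$, of the sheaf with $k=2$ also give admissible functions.

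Put $\omega:=(C^3)!$, and call two nonzero polynomials over $\F$ \emph{associated} if their ratio is an $\omega$-th root of unity. The next lemma is an instance of the Goursat--Kolchin--Ribet criterion \cite[\S1.8]{ESDE}; compare \cite{FKM15}. Each $K^\pm$ stands for either $K$ or $\bar K$.

\begin{lemma}\label{lem:sop}
Let $K$ be $C$-admissible modulo $p$. Let $l_1,\ldots,l_n$ be nonzero polynomials over $\F$, with $l_1$ associated to none of the others.
\begin{itemize}
\item[$(i)$.] If the $l_j$ have degree one in one variable and $\psi$ is any additive character of $\F$, then
$\sum_{t\in\F}\psi(t)\prod_jK^\pm(l_j(t))\ll_n|\F|^{1/2}$.
\item[$(ii)$.] If the $l_j$ are linear forms in two variables, then $\sum_{t\in\F^2}\prod_jK^\pm(l_j(t))\ll_n|\F|^{3/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
For $(i)$, we work on the complement of the zeros of the $l_j$. Let $\mathfrak g_j$ and $\mathfrak g$ be the Lie algebras of the geometric monodromy groups of $l_j^*\mF$ and of $\mathcal L_\psi\oplus\bigoplus_jl_j^*\mF$. Then $\mathfrak g\subset\bigoplus_j\mathfrak g_j$ maps onto each simple summand. It is therefore semisimple, and exactly one of its simple ideals, say $\mathfrak h$, has nonzero image in $\mathfrak g_1$.

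Suppose that $\mathfrak h$ also has nonzero image in $\mathfrak g_j$ for some $j\ne1$. The two projections then have the same kernel. Hence $l_1^*\mathcal A\cong l_j^*\mathcal A$ geometrically, where $\mathcal A\subset\mF\otimes\mF^\vee$ is the sheaf given by the adjoint representation. This sheaf is irreducible of rank at least $3$. It is ramified at $0$, by Definition \ref{def:adm}$(iii)$ and Schur's lemma. So $l_1$ and $l_j$ have the same zero, $l_j=\lambda l_1$ for some $\lambda\in\F^\times$, and $\mathcal A$ is invariant under $t\mapsto\lambda t$.

If $\lambda$ has order $m$, then the irreducible sheaf $\mathcal A$ descends along the cyclic cover $t\mapsto t^m$, so $m$ divides both of its Swan conductors. These are at most $C^3$. They do not both vanish, since the tame geometric fundamental group of $\mathbb G_m$ is abelian. Thus $\lambda^\omega=1$, contrary to the hypothesis.

Consequently $\mathfrak h$ acts on the tensor product sheaf underlying our sum through the first factor only, and it has no nonzero coinvariants. Hence $H^2_c$ vanishes, and $(i)$ follows from the trace formula, the Euler--Poincar\'e formula and Deligne's theorem \cite{Del}.

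For $(ii)$, we may assume $|\F|>n$. After a linear change of variables, every $l_j$ involves $t_1$. We then apply $(i)$ for each $t_2\ne0$, and bound the line $t_2=0$ trivially.
\end{proof}

\subsection{Stratification}
We use the complexity of $\ell$-adic complexes from \cite[\S\S6--7]{QST}, through three properties which hold uniformly in $p$:
\begin{itemize}
\item the complexity of $\mF$ in Definition \ref{def:adm} is bounded in terms of $C$;
\item bounded complexity is preserved by tensor products, and by $f^*$ and $Rf_!$ for varieties and morphisms defined by boundedly many polynomials of bounded degree in boundedly many variables;
\item given a complex of bounded complexity on $\A^n$, one can partition $\A^n$ into boundedly many smooth irreducible locally closed subvarieties of bounded degree, on each of which the cohomology sheaves are lisse of bounded total rank.
\end{itemize}
The following lemma is Xu's principle \cite{Xu}, as generalized in \cite[\S2]{FKMS}. We include the short proof of the form that we need. The degree of a variety means the sum of the degrees of its components.

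\begin{lemma}\label{lem:xu}
Let $\Sigma$ be the trace function of a complex on $\A^n/\F_p$ which is mixed of integer weights and has complexity at most $C'$. Let $\kappa,\nu\in\Z_+$, and suppose that as $\F$ varies,
\[
\sum_{\bb\in\F^n}|\Sigma(\bb)|^{2\kappa}\ll|\F|^{n+\kappa\nu}.
\]
Then there is a closed subvariety $Y\subset\A^n$, of dimension at most $n-\kappa$ and degree $O_{n,C'}(1)$, such that the trace function over $\F_p$ satisfies $\Sigma(\bb)\ll_{n,C'}p^{\nu/2}$ for $\bb\notin Y$.
\end{lemma}

\begin{proof}
Take a partition as above, and let $Y$ be the union of the closures of the pieces of dimension at most $n-\kappa$. Let $U$ be any other piece containing an $\F_p$-point; it is then geometrically irreducible. On $U$ we have $\Sigma=\sum_jn_jt_j$, where the $n_j$ are nonzero integers and the $t_j$ are the trace functions of pairwise non-isomorphic irreducible lisse sheaves $\mathcal H_j$. Each $\mathcal H_j$ is pure of integer weight, and $\sum_j|n_j|\operatorname{rank}\mathcal H_j\ll_{n,C'}1$. It suffices to show that the largest weight $w$ that occurs is at most $\nu$.

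By Deligne's theorem, for $\F=\F_{p^m}$ and $m\to\infty$,
\[
|\F|^{-\dim U-w}\sum_{\bb\in U(\F)}|\Sigma(\bb)|^2=\sum_{i,j}n_in_j\operatorname{Tr}\big(\mathrm{Fr}^m\mid(\mathcal H_i\otimes\mathcal H_j^\vee)_{\pi_1^{\mathrm{geom}}}\big)+o(1),
\]
where $i,j$ run over the sheaves of weight $w$. The Frobenius eigenvalues here have modulus $1$. Since $\mathcal H_i\otimes\mathcal H_j^\vee$ is semisimple, Schur's lemma shows that the eigenvalue $1$ occurs once if $i=j$ and not at all otherwise. So the right-hand side has mean value $\sum_in_i^2\ge1$ over $m$. By H\"older's inequality, $\sum_{U(\F)}|\Sigma|^{2\kappa}\gg|\F|^{\dim U+\kappa w}$ for infinitely many $\F$. Hence $\kappa(w-\nu)\le n-\dim U<\kappa$, and $w\le\nu$.
\end{proof}

\section{From bilinear forms to lattices}\label{sec:lattices}

\subsection{The relevant lattices}
The following setup is in force in this section and in Section \ref{sec:counting}.

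\begin{notation}\label{not:setup}
Let $M\le N$ and $X=MN$. Let $d,e$ be coprime, with $e$ square-free and $1<e\le X^2$, and let $K$ be $C$-admissible modulo $e$. Let $L\ge W\ge1$ satisfy
\[
L^2\le M,\qquad\qquad R:=\frac{X}{dL^2}\ge L.
\]
Let $\mR$ be a nonempty set of primes in $(R,2R]$ not dividing $de$, and put $\mN:=|\mR|X/L^2$. For $r\in\mR$ we write $q=dr$, so that $q\asymp X/L^2$ and $q>N$. For $u\in(\Z/q\Z)^\times$, let
\[
\Lambda_{r,u}:=\{v\in\Z^2:v_2\equiv uv_1\pmod q\}.
\]
Let $\lambda_{r,u}$ be the length of its shortest nonzero vector for the norm $((v_1/M)^2+(v_2/N)^2)^{1/2}$. We call $(r,u)$ \emph{regular} if $\lambda_{r,u}\ge(LW)^{-1}$.
\end{notation}

There are $O(\mN)$ pairs $(r,u)$. For the above norm, $\Lambda_{r,u}$ has covolume $\asymp L^{-2}$. A reduced basis therefore has lengths $\lambda_{r,u}$ and $\asymp L^{-2}/\lambda_{r,u}$, and its angle lies in $[\pi/3,2\pi/3]$.

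For each regular pair we fix a positively oriented reduced basis $(x_1,y_1)$, $(x_2,y_2)$, and put $x=(x_1,x_2)$, $y=(y_1,y_2)$. Then $\Lambda_{r,u}=\{(x\cdot\bi,\,y\cdot\bi):\bi\in\Z^2\}$, and
\begin{equation}\label{eq:basis}
\det(x,y)=q,\qquad y\equiv ux\pmod q,\qquad|x|\ll\frac{WM}{L},\qquad|y|\ll\frac{WN}{L}.
\end{equation}
Both $x$ and $y$ are primitive, because each coordinate maps $\Lambda_{r,u}$ onto $\Z$. There is an integer $B\asymp LW$, with $B\ge L$, such that the lattice points in $[1,M]\times[1,N]$ always have
\[
\bi\in\mB:=\Z^2\cap[-B,B]^2.
\]
Finally, we put $Z_{r,u}:=xy^T$. This matrix has determinant $0$, and $(Z_{r,u})_{12}-(Z_{r,u})_{21}=q$.

\begin{lemma}\label{lem:irregular}
For each $r\in\mR$,
\[
\sum_{u:\ (r,u)\text{ not regular}}\big|\Lambda_{r,u}\cap([1,M]\times[1,N])\big|^2\ll X^{1+o(1)}\frac{L^2}{W^2}.
\]
\end{lemma}

\begin{proof}
Let $\rho\le1$. If $\lambda_{r,u}\le\rho$, then $\Lambda_{r,u}$ contains some $v\ne0$ with $|v_1|\le\rho M$ and $|v_2|\le\rho N$. Neither coordinate vanishes, since $q>N\ge M$. Also $g=(v_1,q)$ divides $v_2$, and $v$ lies in at most $g$ of the lattices. The number of such $u$ is therefore
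\[
\ll\sum_{g\mid q}g\cdot\frac{\rho M}{g}\cdot\frac{\rho N}{g}\ll\rho^2X^{1+o(1)}.
\]
A lattice with $\lambda_{r,u}\asymp\rho$ has $O(\rho^{-1}+L^2)$ points in the box. So each dyadic value $\rho\in[X^{-1},(LW)^{-1}]$ contributes $\ll X^{1+o(1)}(1+\rho^2L^4)$, which suffices as $W\le L$.
\end{proof}

\subsection{Removing the coefficients}
For $\bj,\bj'\in\mB$ and a $2\times2$ matrix $Z$ modulo $e$, define
\begin{equation}\label{eq:G}
\begin{aligned}
\Psi(Z,\bi)&:=K(\bi^TZ\bj)\,\bar{K(\bj^TZ\bi)}\;\bar{K(\bi^TZ\bj')}\,K(\bj'^TZ\bi),\\
G_{\bj,\bj'}(Z)&:=\frac1{|\mB|}\sum_{\bi\in\mB}\Psi(Z,\bi).
\end{aligned}
\end{equation}

\begin{proposition}[From bilinear forms to short sums]\label{prop:reduction}
Let $F$ be $d$-periodic, let $|F|,|\alpha_m|,|\beta_n|\le1$, and put
\[
\mS:=\mathop{\sum_{m\le M}\sum_{n\le N}}_{(mn,d)=1}\alpha_m\beta_nF(mn)K(mn),
\qquad
\mG:=\max_{\substack{\bj,\bj'\in\mB\\ \det(\bj,\bj')\ne0}}\frac1{\mN}\sum_{(r,u)\text{ regular}}|G_{\bj,\bj'}(Z_{r,u})|.
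\]
Then
\[
|\mS|^2\ll X^{2+o(1)}\Big(W^{-2}+W^4\big(L^{-1}+\mG\big)^{1/2}\Big).
\]
\end{proposition}

\begin{proof}
Let $r\in\mR$. The terms with $r\mid mn$ contribute $O(X^{1+o(1)}/R)$ to $\mS$. In the others, $mn$ is a unit modulo $q$ and $F(mn)$ depends only on its class. By Cauchy--Schwarz in this class,
\[
|\mS|^2\ll\frac{X^{2+o(1)}}{R^2}+q\sum_{\substack{mn\equiv m'n'\pmod q\\ (mn,q)=1}}\alpha_m\beta_n\bar{\alpha_{m'}\beta_{n'}}\,K(mn)\bar{K(m'n')}.
\]
The congruence holds exactly when $v=(m,n')$ and $w=(m',n)$ lie in a common lattice $\Lambda_{r,u}$, which is then unique. Let $A(v):=\alpha_{v_1}\bar{\beta_{v_2}}$ if $v\in[1,M]\times[1,N]$ and $(v_1v_2,q)=1$, and $A(v):=0$ otherwise. The last sum equals $\sum_u\mT_{r,u}$, where
\[
\mT_{r,u}:=\sum_{v,w\in\Lambda_{r,u}}A(v)\bar{A(w)}\,K(v_1w_2)\bar{K(w_1v_2)}.
\]
We bound the pairs that are not regular by Lemma \ref{lem:irregular}, and average over $r$. Since $R\ge W$, this gives
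\begin{equation}\label{eq:afterCS}
|\mS|^2\ll\frac{X^{2+o(1)}}{W^2}+\frac{X^2}{L^4}\cdot\frac1\mN\sum_{(r,u)\text{ regular}}|\mT_{r,u}|.
\end{equation}

For a regular pair, write $v=(x\cdot\bi,y\cdot\bi)$ and $w=(x\cdot\bj,y\cdot\bj)$ with $\bi,\bj\in\mB$. Then $v_1w_2=\bi^TZ_{r,u}\bj$ and $w_1v_2=\bj^TZ_{r,u}\bi$, so Cauchy--Schwarz in $\bi$ yields
\[
|\mT_{r,u}|^2\le|\mB|^2\sum_{\bj,\bj'\in\mB}|G_{\bj,\bj'}(Z_{r,u})|.
\]
Only $O(B^3)$ pairs have $\det(\bj,\bj')=0$, and always $G_{\bj,\bj'}\ll X^{o(1)}$. Hence
\[
\frac1\mN\sum_{(r,u)\text{ regular}}|\mT_{r,u}|^2\ll X^{o(1)}B^8(B^{-1}+\mG).
\]
One more application of Cauchy--Schwarz in \eqref{eq:afterCS} finishes the proof, as $B\asymp LW$.
\end{proof}

\section{Complete sums over matrices of rank one}\label{sec:complete}

Given an integer $q$ coprime to $e$, consider the varieties of $2\times2$ matrices
\[
V_3:=\{Z:\det Z=0,\ Z_{12}-Z_{21}\text{ is invertible}\},\qquad V_2:=\{Z:\det Z=0,\ Z_{12}-Z_{21}=q\}.
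\]

\begin{proposition}[Moments of the short sums]\label{prop:moment}
Let $K$ be $C$-admissible modulo a square-free $e$. Let $\kappa\ge2$ and $B\ge1$ be integers with $B^\kappa\ge e^3$, and put $s:=3\kappa$. Then for $\nu\in\{2,3\}$ and all $\bj,\bj'\in\mB$ with $\det(\bj,\bj')\ne0$,
\[
\sum_{Z\in V_\nu(\Z/e\Z)}|G_{\bj,\bj'}(Z)|^{2s}\ll B^3e^{\nu/2+o(1)}.
\]
\end{proposition}

\subsection{Degenerate tuples}
Fix a prime $p\mid e$ with $p\nmid\det(\bj,\bj')$. Any $Z\in V_3(\F)$ has the form $xy^T$ with $\det(x,y)=Z_{12}-Z_{21}\ne0$. It is determined by the ordered pair of its \emph{points} $[x]\ne[y]$ in $\mathbb P^1(\F)$, together with its \emph{scale} $\det(x,y)$. On $V_2$ the scale is fixed. In particular $|V_\nu(\F)|\ll|\F|^\nu$, a bound which holds for every $p\mid e$.

The arguments of $K$ in \eqref{eq:G} are four linear forms in $\bi$, with coefficient vectors
\begin{equation}\label{eq:forms}
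(y\cdot\bj)\,x,\qquad(x\cdot\bj)\,y,\qquad(y\cdot\bj')\,x,\qquad(x\cdot\bj')\,y.
\end{equation}
A tuple $(Z_1,\ldots,Z_{2\kappa})\in V_\nu(\F)^{2\kappa}$ thus gives a list of $8\kappa$ forms. We call it \emph{degenerate} if every form is nonzero and is associated to another entry of the list.

\begin{lemma}\label{lem:degenerate}
The number of degenerate tuples is $O(|\F|^{\kappa\nu})$.
\end{lemma}

\begin{proof}
Call $[x]\in\mathbb P^1(\F)$ \emph{special} if $(x\cdot\bj)^\omega=(x\cdot\bj')^\omega$. As $\bj,\bj'$ are independent, at most $\omega$ points are special.

Let $Z_t=xy^T$ belong to a degenerate tuple, and suppose that $[y]$ is not special. The first form in \eqref{eq:forms} is then associated to none of the other three. So it is associated to a form of some $Z_{t'}$ with $t'\ne t$, and $[x]$ is a point of $Z_{t'}$. The same holds with $x$ and $y$ exchanged.

Say that $t$ has type $i$ if exactly $i$ of the two points of $Z_t$ are special, and let $m_i$ be the number of indices of type $i$. Thus $m_0+m_1+m_2=2\kappa$. At the cost of a bounded factor, we fix the special points and their positions, the equalities among the points, and the associations among the forms.

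At most $m_1$ distinct non-special points occur at indices of type $1$. Any other non-special point of the tuple occurs only at indices of type $0$, and at two or more of them; so there are at most $m_0$ of these. The points can therefore be chosen in $O(|\F|^{m_0+m_1})$ ways. This proves the lemma for $\nu=2$.

For $\nu=3$, join $t\ne t'$ by an edge if a form of $Z_t$ is associated to a form of $Z_{t'}$. Indices of type $0$ or $1$ are not isolated, so this graph has at most $m_2+\frac12(m_0+m_1)$ components. Once the points are fixed, the forms of $Z_t$ are proportional to its scale. Each edge thus determines a ratio of scales up to $O(1)$ possibilities, which leaves one free scale per component. The total exponent is at most $\frac32(m_0+m_1)+m_2\le3\kappa$.
\end{proof}

\subsection{Passing to square-free moduli}

\begin{proof}[Proof of Proposition \ref{prop:moment}]
For $p\mid e$, let $\Psi_p$ be given by \eqref{eq:G} with the factor of $K$ at $p$. For $\bb=(\bi_1,\ldots,\bi_{2s})\in\F^{4s}$, put
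\[
\Sigma_p(\bb):=\sum_{Z\in V_\nu(\F)}\prod_{t=1}^s\Psi_p(Z,\bi_t)\bar{\Psi_p(Z,\bi_{s+t})}.
\]
By the Chinese remainder theorem, the sum to be estimated is the average over $\bb\in\mB^{2s}$ of $\prod_{p\mid e}\Sigma_p(\bb)$, each factor being taken over $\F_p$. Trivially $\Sigma_p(\bb)\ll p^\nu$.

Let $p\nmid\det(\bj,\bj')$. The function $\Sigma_p$ is the trace function of the direct image with compact support, along $V_\nu\times\A^{4s}\to\A^{4s}$, of a tensor product of pullbacks of $\mF$ and $\mF^\vee$, extended by zero. This complex has bounded complexity, and it is mixed of integer weights by \cite{Del}. Exchanging summations,
\[
\sum_{\bb\in\F^{4s}}|\Sigma_p(\bb)|^{2\kappa}=\sum_{Z_1,\ldots,Z_{2\kappa}\in V_\nu(\F)}\Bigg|\sum_{\bi\in\F^2}\prod_{t=1}^\kappa\Psi_p(Z_t,\bi)\bar{\Psi_p(Z_{\kappa+t},\bi)}\Bigg|^{2s}.
\]
If the tuple is not degenerate, then the inner sum either vanishes, because $K(0)=0$, or is $O(|\F|^{3/2})$ by Lemma \ref{lem:sop}$(ii)$. By Lemma \ref{lem:degenerate} and $s\ge\kappa\nu$, the total is
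\[
\ll|\F|^{2\kappa\nu+3s}+|\F|^{\kappa\nu+4s}\ll|\F|^{4s+\kappa\nu}.
\]
Lemma \ref{lem:xu} now gives $Y_p\subset\A^{4s}$, of codimension at least $\kappa$ and bounded degree, outside which $\Sigma_p(\bb)\ll p^{\nu/2}$.

For $g\mid e$ coprime to $\det(\bj,\bj')$, let $\pi(g)$ be the proportion of $\bb\in\mB^{2s}$ which reduce into $Y_p$ for all $p\mid g$. Since $0<|\det(\bj,\bj')|\le2B^2$, our sum is
\[
\ll B^3e^{\nu/2+o(1)}\sum_gg^{3/2}\pi(g).
\]
It remains to show that $\pi(g)\ll e^{o(1)}g^{-3/2}$.

We use the Schwartz--Zippel bound $|Y\cap S^n|\le\deg Y\cdot|S|^{\dim Y}$, valid for varieties $Y\subset\A^n$ and sets $S\subset\F_p$. It gives $\pi(p)\ll\min(p,B)^{-\kappa}$ for primes $p$. Together with the Chinese remainder theorem, it also gives $\pi(g)\ll e^{o(1)}g^{-\kappa}$ for $g\le B$. If $g>B$, then $g$ has either a prime factor above $B^{1/2}$ or a divisor in $(B^{1/2},B]$. In both cases
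\[
\pi(g)\ll e^{o(1)}B^{-\kappa/2}\le e^{-3/2+o(1)}.\qedhere
\]
\end{proof}

\section{Counting congruent matrices}\label{sec:counting}

We return to Notation \ref{not:setup}. For $r\in\mR$, let $\mE_r$ be the number of pairs $(u,u')$ such that $(r,u)$ and $(r,u')$ are regular and $Z_{r,u}\equiv Z_{r,u'}\pmod e$.

\begin{proposition}\label{prop:energy}
One has
\[
\mE_r\ll X^{o(1)}W^4q\Big(1+\frac{N}{Me}+\frac q{e^2}\Big).
\]
\end{proposition}

\begin{proof}
Write $Z_{r,u}=xy^T$ and $Z_{r,u'}=x'y'^T$, and put $M_1:=WM/L$, $N_1:=WN/L$. Modulo any $p\mid e$ the two matrices agree and have rank one, since $p\nmid q$. Comparing their column spaces and their row spaces, we find that
\[
f:=\det(x,x')\ll M_1^2\qquad\text{and}\qquad g:=\det(y,y')\ll N_1^2
\]
are both divisible by $e$.

\textbf{Case 1:} $f=0$. As $x$ and $x'$ are primitive, $x'=\pm x$. Then $\det(x,\pm y')=\det(x,y)$, so $\pm y'=y+tx$ for an integer $t$. Now $Z_{r,u'}-Z_{r,u}=txx^T$, which forces $e\mid t$. From $q\le|x||y|$ we get $t\ll N_1/|x|\ll N_1^2/q$. Since $u$ and $t$ determine $u'$, this case contributes
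\[
\ll q+\frac{N_1^2}{e}\ll q+\frac{W^2qN}{Me}.
\]

\textbf{Case 2:} $g=0$. The symmetric argument gives $O(q+M_1^2/e)$, and $M_1\le N_1$.

\textbf{Case 3:} $fg\ne0$. Put $h:=\det(x',y)$ and $h':=\det(x,y')$. The Pl\"ucker relation reads
\[
hh'=\det(x,y)\det(x',y')-fg=q^2-fg.
\]
The right-hand side is nonzero, because $e\mid fg$, $(e,q)=1$ and $e>1$. So $f,g$ determine $h,h'$ up to $X^{o(1)}$ possibilities. By \eqref{eq:basis} we have $h\equiv-uf\pmod q$, which leaves at most $(f,q)$ values of $u$. Then $x,y$ are known, $x'$ is determined by $f,h$, and $y'$ is determined by $g,h'$. As $(e,q)=1$, this case contributes
\[
\ll X^{o(1)}\sum_{\substack{0<|f|\ll M_1^2\\ e\mid f}}\ \sum_{\substack{0<|g|\ll N_1^2\\ e\mid g}}(f,q)\ll X^{o(1)}\frac{M_1^2N_1^2}{e^2}\ll X^{o(1)}\frac{W^4q^2}{e^2}.\qedhere
\]
\end{proof}

\section{Bilinear forms with Kloosterman sums}\label{sec:bilinear}

\subsection{Admissible kernels}
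The following statement contains Theorem \ref{thm:fact}.

\begin{theorem}\label{thm:general}
Theorem \ref{thm:fact} holds with $\Kl_k(amn;e)$ replaced by $K(mn)$, for any $C$-admissible function $K$ modulo $e$. The implied constant depends only on $C$ and $\eps$.
\end{theorem}

\begin{proof}
By symmetry let $M\le N$, and assume first that $|\alpha_m|,|\beta_n|\le1$. Choose
\[
\kappa:=\lceil80/\eps\rceil,\qquad s:=3\kappa,\qquad L:=X^{\eps/20},\qquad W:=X^{\eps/(48s)}.
\]
Then $W^{12}\le L$. By \eqref{eq:range} we have $L^2\le M$, $R\ge X^{9\eps/10}$ and $e\le X^{4/3}$. So Notation \ref{not:setup} applies, the interval $(R,2R]$ contains $RX^{-o(1)}$ primes not dividing $de$, and $B^\kappa\ge X^4\ge e^3$.

We shall choose $\mR$ and $\nu$ so that every $Z_{r,u}$ lies in $V_\nu$ modulo $e$. Let $\mE$ count the pairs of regular $(r,u),(r',u')$ with $Z_{r,u}\equiv Z_{r',u'}\pmod e$. We apply H\"older's inequality, then Cauchy--Schwarz in the class of $Z_{r,u}$ modulo $e$, and then Proposition \ref{prop:moment}. This gives
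\begin{equation}\label{eq:holder}
\mG^{2s}\ll\max_{\bj,\bj'}\Big(\frac1\mN\sum_{(r,u)\text{ regular}}|G_{\bj,\bj'}(Z_{r,u})|^s\Big)^2\ll X^{o(1)}B^3\,\frac{\mE e^{\nu/2}}{\mN^2},
\end{equation}
the maximum being over the same pairs as in the definition of $\mG$. We claim that one can arrange
\begin{equation}\label{eq:claim}
\frac{\mE e^{\nu/2}}{\mN^2}\ll(LW)^4X^{-\eps+o(1)}.
\end{equation}

\textbf{Case 1:} $e\le X^{1-\eps}$. Let $\mR$ consist of a single prime $r$, and take $\nu=2$ with $q=dr$. Then $\mN\asymp q\asymp X/L^2$, and Proposition \ref{prop:energy} gives
\[
\frac{\mE e}{\mN^2}\ll X^{o(1)}W^4\Big(\frac{L^2e}{X}+\frac{L^2}{M^2}+\frac1e\Big).
\]
This implies \eqref{eq:claim}, since $M,e\ge X^\eps$.

\textbf{Case 2:} $e>X^{1-\eps}$. Then \eqref{eq:range} forces $de^{3/2}\le X^{2-2\eps}$. Let $\mR$ contain all the primes in $(R,2R]$ not dividing $de$, and take $\nu=3$. Here $N/M\le e$ and $q\ll e^2$, so $\mE_r\ll X^{o(1)}W^4q$. The congruence $Z_{r,u}\equiv Z_{r',u'}\pmod e$ implies $r\equiv r'\pmod e$. By Cauchy--Schwarz,
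\[
\mE\le\sum_{r\equiv r'\pmod e}\sqrt{\mE_r\mE_{r'}}\ll X^{o(1)}W^4\Big(1+\frac Re\Big)\mN.
\]
Since $\mN=X^{1+o(1)}R/L^2$, we obtain
\[
\frac{\mE e^{3/2}}{\mN^2}\ll X^{o(1)}W^4\Big(\frac{L^4de^{3/2}}{X^2}+\frac{L^2e^{1/2}}{X}\Big)\ll X^{o(1)}(LW)^4\big(X^{-2\eps}+X^{-1/3}\big),
\]
and \eqref{eq:claim} follows again.

By \eqref{eq:holder} and \eqref{eq:claim}, we have $\mG^{2s}\ll(LW)^7X^{-\eps+o(1)}\ll X^{-\eps/2}$, that is, $\mG\ll W^{-12}$. Proposition \ref{prop:reduction} now gives
\begin{equation}\label{eq:bounded}
\mS\ll X^{1+o(1)}W^{-1}.
\end{equation}

For general coefficients, normalize so that $\|\alpha\|^2=M$ and $\|\beta\|^2=N$, and put $T:=W^{1/3}$. Then $\sum_m|\alpha_m|\le M$, and the terms with $|\alpha_m|>T$ contribute at most $M/T$ to this sum; likewise for $\beta$. We bound these terms trivially and apply \eqref{eq:bounded} to the rest, obtaining
\[
\mS\ll X^{1+o(1)}\big(T^{-1}+T^2W^{-1}\big)\ll\|\alpha\|\|\beta\|X^{1/2+o(1)}W^{-1/3}.
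\]
Finally $s\le243/\eps$, so $W^{1/3}\ge X^{\eps^2/34992}$.
\end{proof}

\subsection{Classical Kloosterman sums}

\begin{corollary}\label{cor:classical}
Let $\eps\in(0,\frac13]$ and $c=de$, with $(d,e)=1$ and $e$ square-free. Suppose that $M,N,e\in[c^\eps,c]$ and $MN\ge c^\eps\Theta(d,e)$. Then \eqref{eq:main} holds with $\delta=10^{-7}\eps^2$.
\end{corollary}

\begin{proof}
At the cost of a factor $c^{o(1)}$, fix the coprime divisors $g_1=(m,c)$ and $g_2=(n,c)$. These conditions can be absorbed into $\alpha$ and $\beta$. Put $g:=g_1g_2$.

If $p$ divides exactly one of $m,n$, then $S(m,n;p^j)$ equals $-1$ for $j=1$ and $0$ for $j\ge2$. By twisted multiplicativity, we may therefore assume that $g$ is square-free and coprime to $c/g$. Writing $d':=d/(d,g)$ and $e':=e/(e,g)$, we then have $(mn,d'e')=1$ and
\[
S(am,n;c)=\mu(g)\sqrt{c/g}\;\Kl_2(a_1mn;d')\,\Kl_2(a_2mn;e')
\]
for some units $a_1,a_2$ independent of $m,n$.

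If $g>c^{\eps/2}$, the Weil bound already saves $c^{\eps/4}$. Otherwise $e'\ge c^{\eps/2}$. We have $\Theta(d',e')\le\Theta(d,e)$ and $c^{1/2}\le\Theta(d,e)\le X\le c^2$. So Theorem \ref{thm:fact} applies to $d',e'$ with $\eps/4$ in place of $\eps$, taking $F(n)=\Kl_2(a_1n;d')/\tau(d')$ with $\tau$ the divisor function. It saves $X^{\eps^2/640000}\ge c^{\eps^2/1280000}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $(i)$, let $d$ be the given divisor and $e:=c/d$, so that $\Theta(d,e)=d\le c^{-\eps/2}MN$. We may assume $\eps\le1$. If $e\ge c^{\eps/4}$, apply Corollary \ref{cor:classical} with $\eps/4$. Otherwise apply it with $d$ and $e$ exchanged, noting that $\Theta(e,d)\le d$.

For $(ii)$, we first find a divisor $d\in[c^\eta,c^{2/3}]$. If $c$ has a prime factor $p\ge c^{1/3}$, take $d:=c/p$. If not, multiply prime factors of $c$ until the product first reaches $c^{1/3}$. Then $e:=c/d\ge c^{1/3}$, and
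\[
\Theta(d,e)\le\max\big(d,\ c^{3/4}d^{-1/4}\big)\le c^{3/4-\eta/4}.
\]
Corollary \ref{cor:classical} applies with $\min(\eps,\frac13)$.
\end{proof}

\begin{remark}
Part $(ii)$ remains true for any $c$ whose square-full part is at most $c^{2/3}$. One places that part in $d$ at the outset, and uses only the primes $p\,\|\,c$ in the construction.
\end{remark}

\section{Sums over primes}\label{sec:primes}

\begin{proof}[Proof of Theorem \ref{thm:primes}]
We allow any $C$-admissible $K$ modulo $e$. The left-hand side equals $\sum_{n\le X}\Lambda(n)F(n)K(n)$ for some $d$-periodic $F$ with $|F|\le1$, supported on $(n,d)=1$. We apply Vaughan's identity \cite[\S13.4]{IK} with both parameters equal to $X^{\eps/10}$.

The Type II sums split into dyadic blocks with $M,N\ge X^{\eps/10}$, $MN\ll X$ and divisor-bounded coefficients. Blocks with $MN\le X^{1-\eps/2}$ are bounded trivially. In the others, we remove the condition $mn\le X$ by Perron's formula, at a logarithmic cost. Theorem \ref{thm:general}, with $\eps/20$ in place of $\eps$, then gives a power saving.

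For the Type I sums, by partial summation it is enough to prove that
\begin{equation}\label{eq:typeI}
\sum_{n\le Y}F(mn)K(mn)\ll\frac{X^{1-\eps/4+o(1)}}{m}\qquad\text{for }m\le X^{\eps/5},\ Y\le X/m.
\end{equation}
The sum vanishes unless $(m,de)=1$. By Cauchy--Schwarz in the class of $n$ modulo $d$, its squared modulus is at most
\[
d\sum_{|h|\le Y/d}\Big|\sum_{n\in I_h}K(mn)\bar{K(mn+mhd)}\Big|,
\]
for some intervals $I_h\subset[1,Y]$. For $h\ne0$ we complete the inner sum and apply Lemma \ref{lem:sop}$(i)$ at each prime $p\mid e$ not dividing $h$. This bounds it by $X^{o(1)}(h,e)^{1/2}(Ye^{-1/2}+e^{1/2})$. The total is therefore
\[
\ll X^{o(1)}\big(dY+Y^2e^{-1/2}+Ye^{1/2}\big).
\]
Since $d\le X^{1-\eps}$, $X^\eps\le e\le X^{4/3}$ and $X/m\ge X^{1-\eps/5}$, this is $\ll(X/m)^2X^{-\eps/2+o(1)}$, which proves \eqref{eq:typeI}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:primes}]
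We have $X^{1/2}\ll p_1,p_2\ll X^{1-\eps}$, so the preceding proof applies, with a smaller $\eps$, when $\{d,e\}=\{p_1,p_2\}$ in either order. Discarding prime powers and using partial summation, we get
\begin{equation}\label{eq:primesum}
\sum_{\text{prime }\ell\le X}F(\ell)K(\ell)\ll X^{1-\delta}
\end{equation}
for bounded $F$ modulo one of the primes and admissible $K$ modulo the other. The first claim follows by twisted multiplicativity.

For $\ell\nmid c$, write $\Kl_2(a\bar p_2^{\,2}\ell;p_1)=2\cos\theta_1$ and $\Kl_2(a\bar p_1^{\,2}\ell;p_2)=2\cos\theta_2$, with $\theta_1,\theta_2\in[0,\pi]$. Then $S(a,\ell;c)/\sqrt c=4\cos\theta_1\cos\theta_2$. For $j\ge1$, each function $\ell\mapsto\sin((j+1)\theta_i)/\sin\theta_i$ is admissible modulo $p_i$. By \eqref{eq:primesum}, every nontrivial irreducible character of $\mathrm{SU}_2\times\mathrm{SU}_2$ has mean $o(1)$ on the pairs $(\theta_1,\theta_2)$. Weyl's criterion completes the proof.
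\end{proof}

\end{document}
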